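\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=1in,right=1in,top=0.9in,bottom=0.9in]{geometry}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{A counterexample to the Erd\H{o}s--Simonovits limit conjecture and undecidability of Tur\'an exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The undecidability of inequalities between homomorphism densities comes from arithmetic hidden in extremal problems on dense graphs. We show that arithmetic is also present in degenerate Tur\'an problems, where all densities tend to zero. Erd\H{o}s and Simonovits conjectured that for every finite family $\cF$ of graphs with a bipartite member, $\ex(n,\cF)/n^{\alpha}$ tends to a positive limit for some $\alpha$. We disprove this with a family of two graphs: the four-cycle and a connected bipartite graph on $15$ vertices. Its Tur\'an number has order $n^{3/2}$, but is asymptotic to $\frac12 n^{3/2}$ exactly when $n$ is asymptotic to a power of $4$. We also show that no algorithm decides whether the Tur\'an exponent of a finite family of uniform hypergraphs is smaller than a given integer.
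\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple, and $N(w)$ denotes the neighborhood of a vertex $w$. Given a family $\cF$ of graphs, a graph is \emph{$\cF$-free} if it has no subgraph isomorphic to a member of $\cF$. The \emph{Tur\'an number} $\ex(n,\cF)$ is the largest number of edges in an $\cF$-free graph on $n$ vertices. We use the same notation for $r$-uniform hypergraphs, which we call \emph{$r$-graphs}.

How complicated can the answer to an extremal problem be? For dense graphs, Hatami and Norin \cite{HN11} proved that the validity of polynomial inequalities between homomorphism densities is undecidable, and Blekherman, Raymond and Wei \cite{BRW22} extended this to graphs with real edge weights. Both proofs rest on what is called in \cite{BRW22} an \emph{integrality feature}: an inequality that is tight only on structures indexed by a discrete set of numbers. Tur\'an densities of hypergraphs are now also known to be undecidable; see \cite{LL26} and the references there.

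These results say nothing about \emph{degenerate} Tur\'an problems, those in which the extremal edge density tends to zero. For graphs, this is the case in which $\cF$ has a bipartite member. Here Erd\H{o}s and Simonovits expected regular behavior. They conjectured that the following question has a positive answer, even with $\alpha$ rational; see \cite{Erd67} and, for finite families, \cite[Conjecture 1.6]{FS13}.

\begin{problem}[Erd\H{o}s and Simonovits]\label{p1}
Let $\cF$ be a finite family of graphs with a bipartite member. Are there constants $\alpha$ and $c>0$ such that $\ex(n,\cF)/n^{\alpha}\to c$ as $n\to\infty$?
\end{problem}

The model case is $\ex(n,C_4)=(\frac12+o(1))n^{3/2}$ \cite{KST54,ERS66,Bro66}, which F\"uredi \cite{Fur96} extended to every $K_{2,t}$. Bukh and Conlon \cite{BC18} showed that every rational number between $1$ and $2$ is the exponent of some finite family. The analogous statement for $3$-graphs fails by the theorem of Ruzsa and Szemer\'edi \cite{RS78}. To our knowledge, Problem \ref{p1} was open for graphs, apart from trivial issues with families of forests.

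We show that the answer is negative. The reason is an integrality feature, which appears as soon as one more graph is forbidden together with $C_4$. Let $\Lambda$ be the bipartite graph with parts
\[
\{x,y,s,t,z_{11},z_{12},z_{21},z_{22}\}\quad\text{and}\quad\{\ell,a_1,a_2,b_1,b_2,u,v\},
\]
in which
\begin{gather*}
N(\ell)=\{x,y,s,t\},\qquad N(a_i)=\{x,z_{i1},z_{i2}\},\qquad N(b_j)=\{y,z_{1j},z_{2j}\},\\
N(u)=\{s,z_{11},z_{22}\},\qquad N(v)=\{t,z_{12},z_{21}\}.
\end{gather*}
This graph is connected, and has $15$ vertices, $22$ edges and minimum degree $2$. It is the incidence graph of the classical construction of a harmonic range $x,y,s,t$ on a line $\ell$.

\begin{theorem}\label{thm:main}
Let $\cF=\{C_4,\Lambda\}$, and let $n$ tend to infinity along any sequence of integers. Then
\[
\ex(n,\cF)=\Big(\frac12+o(1)\Big)n^{3/2}
\]
along this sequence if and only if $n=(1+o(1))4^{k}$ for some integers $k=k(n)$.
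\end{theorem}

\begin{corollary}\label{cor:limit}
For $\cF=\{C_4,\Lambda\}$ we have
\[
\frac1{16}\leq\liminf_{n\to\infty}\frac{\ex(n,\cF)}{n^{3/2}}<\limsup_{n\to\infty}\frac{\ex(n,\cF)}{n^{3/2}}=\frac12 .
\]
In particular, there are no $\alpha$ and $c>0$ with $\ex(n,\cF)/n^\alpha\to c$.
\end{corollary}

One may give up on the constant and ask only for the exponent. For hypergraphs, even this cannot be done by an algorithm.

\begin{theorem}\label{thm:undecidable}
The following problem is undecidable:
\begin{itemize}
\item \textsc{Instance:} Positive integers $r$ and $\rho$, and a finite family $\cF$ of $r$-graphs.
\item \textsc{Question:} Is there a $\delta>0$ such that $\ex(n,\cF)=O(n^{\rho-\delta})$?
\end{itemize}
\end{theorem}

Theorem \ref{thm:main} is our main result, and its proof is elementary and self-contained. Theorem \ref{thm:undecidable} is a short reduction from a theorem of Yashfe \cite{Yas25}. We do not settle Problem \ref{p1} for a single forbidden graph, nor its weaker form asking only for $\ex(n,\cF)=\Theta(n^\alpha)$ with $\alpha$ rational. We also do not know whether Theorem \ref{thm:undecidable} has an analogue for graphs.

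\subsection{Proof Idea and Challenges}

Dense $C_4$-free graphs come from projective planes. The limit of $\ex(n,C_4)/n^{3/2}$ exists because every large integer is close to a prime. If an extra forbidden graph allowed only planes of characteristic $2$, then the available orders would be far apart. For complete planes, the following theorem of Gleason provides such a restriction. We use it only as motivation.

\begin{theorem*}[\cite{Gle56}]
A finite projective plane in which the three diagonal points of every quadrangle are collinear is the plane over a field of characteristic $2$.
\end{theorem*}

A copy of $\Lambda$ is precisely a quadrangle whose diagonal points are not collinear. The dependence of incidence configurations on the characteristic was also exploited, for generalized quadrangles, in OpenAI's counterexample to a different conjecture of Erd\H{o}s and Simonovits, the compactness conjecture \cite{OAI26}.

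There are two difficulties in turning Gleason's theorem into a bound on Tur\'an numbers. First, a $C_4$-free graph with $(\frac12-o(1))n^{3/2}$ edges is not known to be close to any projective plane. It also has no division into points and lines, so we must check that the configurations we build have distinct vertices. Second, every geometric identity holds only for most choices of its arguments. We cannot prove that the order is a power of $2$ by repeatedly doubling a substructure, because the errors would accumulate over an unbounded number of steps.

We therefore do not reconstruct a plane. From three vertices with a common neighbor we extract a single partial Latin square, of order $(1+o(1))\sqrt n$. The absence of $\Lambda$ gives this square almost the maximum possible number of $2\times2$ subsquares. We then recover an exact group from the square in a bounded number of steps.

\subsubsection{Main Results in Detail}

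A \emph{partial Latin square of order $m$} is a partially defined map $L:A\times B\to C$, where $|A|=|B|=|C|=m$, which is injective in each row and in each column. An \emph{ordered intercalate} is a quadruple $(a_1,a_2,b_1,b_2)\in A^2\times B^2$ with $a_1\neq a_2$ and $b_1\neq b_2$ such that
\[
L(a_1,b_1)=L(a_2,b_2)\quad\text{and}\quad L(a_1,b_2)=L(a_2,b_1),
\]
all four values being defined. It is determined by $(a_1,a_2,b_1)$, so there are fewer than $m^3$ of them. The two ingredients of Theorem \ref{thm:main} are the following.

\begin{proposition}\label{prop:square}
Consider a sequence of $\{C_4,\Lambda\}$-free graphs with $n\to\infty$ vertices and $(\frac12+o(1))n^{3/2}$ edges. Then there are partial Latin squares of order $m=(1+o(1))\sqrt n$ with $(1-o(1))m^3$ ordered intercalates.
\end{proposition}

\begin{proposition}\label{prop:integrality}
Let $0<\eps\leq10^{-7}$. If a partial Latin square of order $m$ has at least $(1-\eps)m^3$ ordered intercalates, then $|2^k/m-1|\leq60\sqrt\eps$ for some integer $k$.
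\end{proposition}

Proposition \ref{prop:integrality} is the integrality feature. It is a stable form of the fact that the Latin squares with the maximum conceivable number of intercalates come from elementary abelian $2$-groups \cite{HW81}. Recovering a group from an identity that holds almost everywhere is a familiar idea; see \cite{BLR93} and the discussion in \cite{GL20}. We give a direct proof of the version we need.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Properties of polarity graphs in characteristic two}

Let $q$ be a prime power. The \emph{polarity graph} $P_q$ \cite{ERS66,Bro66} has as its vertices the $q^2+q+1$ points of the projective plane over $\FF_q$. Two distinct points are adjacent if they are orthogonal for the standard bilinear form on $\FF_q^3$. The points orthogonal to a point $w$ form a line $w^\perp$, and distinct points give distinct lines. Hence $P_q$ is $C_4$-free, and each of its degrees is $q$ or $q+1$.

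\begin{lemma}\label{lem:polarity}
If $q$ is a power of $2$, then $P_q$ is $\Lambda$-free.
\end{lemma}

\begin{proof}
Suppose that $P_q$ contains a copy of $\Lambda$. Replace each of the vertices $\ell,a_1,a_2,b_1,b_2,u,v$ by its orthogonal line, keeping the same name. We obtain eight distinct points and seven distinct lines with all the incidences prescribed by $\Lambda$. No $z_{ij}$ lies on $\ell$, since $a_i$ and $\ell$ already meet in $x$.

Choose affine coordinates with $\ell$ as the line at infinity and with $x,y$ as the directions of the two axes. Then $z_{ij}=(\alpha_i,\beta_j)$ for some $\alpha_1\neq\alpha_2$ and $\beta_1\neq\beta_2$. The line $u$ has direction $(\alpha_2-\alpha_1,\beta_2-\beta_1)$, and $v$ has direction $(\alpha_2-\alpha_1,\beta_1-\beta_2)$. These agree in characteristic $2$. Thus $s=t$, a contradiction.
\end{proof}

\subsection{Obtaining a Latin square}\label{subsec:square}

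In this subsection we prove Proposition \ref{prop:square}. Let $G$ be a graph from the given sequence. We first remove the edges at vertices of large degree.

\begin{lemma}\label{lem:degree}
After deleting $o(n^{3/2})$ edges, we may assume that $G$ has maximum degree at most $m$, where $m=(1+o(1))\sqrt n$ is an integer.
\end{lemma}

\begin{proof}
Since $G$ is $C_4$-free, its degrees satisfy $\sum_w d_w(d_w-1)\leq n(n-1)$. Together with $\sum_wd_w=(1+o(1))n^{3/2}$, this gives
\[
\sum_w(d_w-\sqrt n)^2\leq\eta^4n^2
\]
for some $\eta\in(0,1)$ with $\eta=o(1)$. If $d_w>(1+\eta)\sqrt n$, then
\[
d_w\leq\frac2\eta(d_w-\sqrt n)\leq\frac{2(d_w-\sqrt n)^2}{\eta^2\sqrt n}.
\]
So at most $2\eta^2n^{3/2}$ edges meet such vertices. Delete these edges and take $m=\lfloor(1+\eta)\sqrt n\rfloor$.
\end{proof}

\begin{definition}
Two distinct vertices $w,w'$ of $G$ are \emph{joined} if they have a common neighbor. This neighbor is unique, and we denote it by $w\vee w'$.
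\end{definition}

By convexity, the number of ordered joined pairs is $\sum_wd_w(d_w-1)=(1-o(1))n^2$. Write this number as $(1-\theta^2)n^2$, where $\theta>0$ and $\theta=o(1)$. Call a vertex \emph{typical} if it is joined to at least $(1-\theta)n$ vertices. At most $\theta n$ vertices are not typical, and they meet $o(n^{3/2})$ edges. Hence, for large $n$, there is a typical vertex $\ell$ with two distinct typical neighbors $x$ and $y$. We fix these three vertices.

Enlarge $N(x)$ and $N(y)$ by dummy elements to sets $A$ and $B$ of size $m$. Their elements are the \emph{rows} and the \emph{columns}.

\begin{definition}
A \emph{cell} is a vertex $z\notin N(\ell)$ which is joined to both $x$ and $y$. Its \emph{position} is $(z\vee x,z\vee y)\in A\times B$. An ordered pair of vertices $(z,z')$ \emph{has a direction} if $z$ is joined to $z'$ and $z\vee z'$ is joined to $\ell$. The direction is then the vertex $(z\vee z')\vee\ell\in N(\ell)$.
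\end{definition}

The two coordinates of a cell are different vertices, because the only common neighbor of $x$ and $y$ is $\ell$. A cell is therefore determined by its position. There are at least $(1-2\theta)n-m$ cells, so all but $o(m^2)$ positions are occupied. Also, at most $\theta^2n^2+\theta nm^2=o(m^4)$ ordered pairs of vertices have no direction.

Call $(a_1,a_2,b_1,b_2)\in A^2\times B^2$ a \emph{rectangle} if $a_1\neq a_2$, $b_1\neq b_2$, each position $(a_i,b_j)$ is occupied by a cell $z_{ij}$, and both $(z_{11},z_{22})$ and $(z_{12},z_{21})$ have directions. Each of these two pairs of cells determines the quadruple. It follows that there are $(1-o(1))m^4$ rectangles. For a rectangle, put
\[
u=z_{11}\vee z_{22},\qquad v=z_{12}\vee z_{21},\qquad s=u\vee\ell,\qquad t=v\vee\ell .
\]
With these names, every rectangle defines a homomorphism from $\Lambda$ to $G$.

\begin{lemma}\label{lem:close}
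Only $O(m^3)$ rectangles have $s\neq t$.
\end{lemma}

\begin{proof}
A given vertex plays the role of a given $z_{ij}$ in at most $m^2$ rectangles. The same bound holds for the roles $u$ and $v$, since the corresponding two cells must be among its neighbors. A given vertex plays the role of a given one of $a_1,a_2,b_1,b_2$ in at most $m^3$ rectangles. This bound also holds for $s$ and $t$, since there are at most $m$ choices for $u$ or $v$.

Let
\[
X=N(x)\cup N(y)\cup N(\ell),\qquad X_0=\{\ell,x,y\}\cup\big(N(x)\cap N(\ell)\big)\cup\big(N(y)\cap N(\ell)\big).
\]
Then $|X|\leq3m$ and $|X_0|\leq5$. Discard the rectangles in which
\begin{enumerate}
\item one of $z_{11},z_{12},z_{21},z_{22},u,v$ lies in $X$, or
\item one of $a_1,a_2,b_1,b_2,s,t$ lies in $X_0$, or
\item two of the four cells lie in the same row or column and are adjacent.
\end{enumerate}
The bounds above show that (1) and (2) remove $O(m^3)$ rectangles. So does (3). For example, if $z_{11}$ and $z_{12}$ are adjacent, then $z_{12}=z_{11}\vee a_1$, and the rectangle is determined by $z_{11}$ and $a_2$.

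Suppose that a remaining rectangle has $s\neq t$. The vertices $\ell,x,y,a_1,a_2,b_1,b_2,s,t$ lie in $X$. They are distinct by (2): an equality $a_i=b_j$ would force $a_i=\ell$, and an equality of a row or a column with $s$ or $t$ would put that vertex in $X_0$. By (1), the other six vertices lie outside $X$. The four cells are distinct, and $u\neq v$ because $s\neq t$. The vertex $u$ is adjacent to $z_{11}$ and $z_{22}$, so it differs from both, and by (3) it differs from $z_{12}$ and $z_{21}$. The same argument applies to $v$. All $15$ vertices are thus distinct, and $G$ contains $\Lambda$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
By Lemma \ref{lem:close}, the two directions agree in $(1-o(1))m^4$ rectangles. As $|N(\ell)|\leq m$, we can fix a vertex $s\in N(\ell)$ which is the common value of the two directions in at least $(1-o(1))m^3$ rectangles. We have $s\neq x$, since otherwise such a rectangle would satisfy $a_1=z_{11}\vee x=u=z_{22}\vee x=a_2$. Similarly $s\neq y$.

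Enlarge $N(s)$ to a set $C$ of size $m$. If the position $(a,b)$ is occupied by a cell $z$ which is joined to $s$, set $L(a,b)=z\vee s$. Otherwise leave $L(a,b)$ undefined.

Suppose that two distinct cells in row $a$ receive the same value $c$. Both $a$ and $c$ are common neighbors of these cells, so $a=c$. Then $a$ is a common neighbor of $x$ and $s$, which means that $a=\ell$. This is impossible, as cells lie outside $N(\ell)$. The argument for columns is the same, so $L$ is a partial Latin square of order $m$.

Finally, every rectangle in which both directions equal $s$ satisfies
\[
L(a_1,b_1)=u=L(a_2,b_2)\quad\text{and}\quad L(a_1,b_2)=v=L(a_2,b_1),
\]
and hence is an ordered intercalate.
\end{proof}

\subsection{Completion of the proof}

It remains to show that the order of the square is close to a power of $2$. We regard its rows as permutations. For permutations $g,h$ of a finite set $\Omega$, let $d(g,h)$ be the fraction of points of $\Omega$ on which they differ. This metric is invariant under multiplication on either side. All expectations below are over uniform choices.

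\begin{lemma}\label{lem:group}
Let $0<\eps\leq10^{-6}$, let $|A|=|\Omega|=m$, and let $(g_a)_{a\in A}$ be permutations of $\Omega$ such that
\begin{enumerate}
\item at least $(1-\eps)m^2$ elements of $\Omega^2$ have the form $(\omega,g_a\omega)$;
\item $\EE_a\,d(g_a^2,1)\leq\eps$ and $\EE_{a,a'}\,d(g_ag_{a'},g_{a'}g_a)\leq\eps$.
\end{enumerate}
Then $|2^k/m-1|\leq30\sqrt\eps$ for some integer $k$.
\end{lemma}

The proof is in Appendix \ref{app:group}.

\begin{proof}[Proof of Proposition \ref{prop:integrality}]
At least $(1-\eps)m^3$ triples $(a_1,a_2,b_1)$ extend to ordered intercalates. In particular, $L$ is defined in at least $(1-\eps)m^2$ positions. Extend each row $L(a,\cdot)$ arbitrarily to a bijection $\pi_a:B\to C$. For an ordered intercalate, $\pi_{a_2}^{-1}\pi_{a_1}$ exchanges $b_1$ and $b_2$, so its square fixes $b_1$. Therefore
\[
\EE_{a,a'}\,d\big((\pi_a^{-1}\pi_{a'})^2,1\big)\leq\eps .
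\]
By averaging, there is a row $a_0$ for which the permutations $g_a=\pi_{a_0}^{-1}\pi_a$ of $\Omega=B$ satisfy $\EE_a\,d(g_a^2,1)\leq\eps$. We have $g_a^{-1}g_{a'}=\pi_a^{-1}\pi_{a'}$. Passing from $g_ag_{a'}$ to $g_{a'}g_a$ through $g_a^{-1}g_{a'}$ and $g_{a'}^{-1}g_a$ gives
\[
d(g_ag_{a'},g_{a'}g_a)\leq d(g_a^2,1)+d\big((g_a^{-1}g_{a'})^2,1\big)+d(g_{a'}^2,1),
\]
and the right side has mean at most $3\eps$. Since $L$ is injective in each column, the pairs $(b,g_ab)$ with $L(a,b)$ defined are all distinct. Thus Lemma \ref{lem:group} applies with $3\eps$ in place of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality $\sum_wd_w(d_w-1)\leq n(n-1)$ and convexity give $\ex(n,\cF)\leq(\frac12+o(1))n^{3/2}$ for all $n$.

Suppose that $n=(1+o(1))4^k$, and let $q=2^k$. By Lemma \ref{lem:polarity}, $P_q$ is $\cF$-free. Deleting $o(n)$ vertices from it, or adding $o(n)$ isolated vertices, gives an $\cF$-free graph with $n$ vertices and $(\frac12+o(1))n^{3/2}$ edges.

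Conversely, suppose that $\ex(n,\cF)=(\frac12+o(1))n^{3/2}$ along the sequence. Propositions \ref{prop:square} and \ref{prop:integrality} give integers $m$ and $k$ with $m=(1+o(1))\sqrt n$ and $m=(1+o(1))2^k$. Hence $n=(1+o(1))4^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The upper bound just noted and Theorem \ref{thm:main}, applied to $n=4^k$, show that the upper limit is $\frac12$. The theorem also shows that the ratio does not tend to $\frac12$ along $n=2\cdot4^k$, so the lower limit is smaller. For the first inequality, let $q$ be the largest power of $2$ with $q^2+q+1\leq n$. Then $q\geq(\frac12-o(1))\sqrt n$, and $P_q$ has at least $\frac12q^3\geq(\frac1{16}-o(1))n^{3/2}$ edges. These bounds force $\alpha=\frac32$ in Problem \ref{p1}, and for this value there is no limit.
\end{proof}

\section{Proof of Theorem \ref{thm:undecidable}}

For random variables $X_1,\dots,X_k$ and $I\subseteq[k]$, write $H(X_I)$ for the joint entropy of $(X_i)_{i\in I}$. A function $h$ on the subsets of $[k]$ is \emph{almost entropic} if for every $\eps>0$ there are finitely valued random variables with $|H(X_I)-h(I)|<\eps$ for all $I$. The almost entropic functions form a closed convex cone \cite{ZY97}, so the base of the logarithm does not matter.

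\begin{theorem*}[\cite{Yas25}]
It is undecidable whether a given function from the subsets of $[k]$ to the nonnegative integers is almost entropic. Here $k$ is part of the input.
\end{theorem*}

We encode such a function $h$ by restricting the intersections of edges. The link between entropy and the size of relations with functional dependencies is known from database theory \cite{GT17}. Our task is to express the dependencies by finitely many unlabeled forbidden hypergraphs.

Put $\rho=h([k])$. We may assume that $h(\emptyset)=0$, that $h(I)\leq\rho$ for all $I$, and that $\rho\geq1$, since the other cases are trivial to decide. For each nonempty $I\subseteq[k]$, take sets $A_I$ and $B_I$ of sizes $h(I)$ and $\rho-h(I)$, all pairwise disjoint. Let $R$ be their union and let $r=|R|$. For each nonempty $I$ we impose the \emph{rules}
\[
A_I\to\bigcup_{i\in I}A_{\{i\}},\qquad\bigcup_{i\in I}A_{\{i\}}\to A_I,\qquad A_I\cup B_I\to R .
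\]
A set $J\subseteq R$ is \emph{closed} if, for every rule $P\to P'$, the inclusion $P\subseteq J$ implies $P'\subseteq J$.

\begin{definition}
An edge $e$ of an $r$-graph is \emph{orderly} if there is a bijection $\lambda_e:e\to R$ such that $\lambda_e(e\cap f)$ is closed for every edge $f$. Let $\cF_h$ consist, up to isomorphism, of the $r$-graphs with at most $2^r$ edges and no isolated vertices in which some edge is not orderly.
\end{definition}

The family $\cF_h$ is finite and can be computed from $h$. Whether $e$ is orderly depends only on the set of intersections $e\cap f$, of which there are at most $2^r$. Hence an $r$-graph is $\cF_h$-free if and only if all its edges are orderly.

\begin{lemma}\label{lem:lower}
If $h$ is almost entropic, then $\ex(n,\cF_h)\geq n^{\rho-o(1)}$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and choose $X_1,\dots,X_k$ with $|H(X_I)-h(I)|<\eps$, using logarithms to base $2$. For large $N$, approximate the law of $(X_1,\dots,X_k)$ by a law whose probabilities are multiples of $1/N$. Let $\cT$ be the set of sequences of length $N$ having this empirical distribution, and let $\cT_I$ be its projection to the variables in $I$.

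By Stirling's formula, $|\cT_I|=2^{N(H(X_I)+o(1))}$. The fibers of $\cT\to\cT_I$ have equal size, because $S_N$ acts transitively on $\cT$. Put $q=2^N$ and $M=\lceil2^{4\eps N}\rceil$. For large $N$, we can choose an injection from $\cT_I$ to $[q]^{A_I}\times[M]$, and an injection from each fiber to $[q]^{B_I}\times[M]$. Do this for every nonempty $I$. By the pigeonhole principle, there is a set $\cT'\subseteq\cT$ on which all the $[M]$-coordinates are constant and
\[
|\cT'|\geq|\cT|/M^{2^{k+1}}\geq q^{\rho-O_k(\eps)} .
\]

Each element of $\cT'$ now has a code $c\in[q]^R$. Two codes agree on $A_I$ exactly when the two elements have the same projection to $\cT_I$. If they agree on $A_I\cup B_I$, then the elements are equal. So distinct elements have distinct codes, and any two codes agree on a closed set. The sets $\{(j,c_j):j\in R\}$ are therefore the edges of an $r$-graph on $R\times[q]$ in which every edge is orderly. This gives $\ex(r2^N,\cF_h)\geq2^{N(\rho-O_k(\eps))}$ for all large $N$. The lemma follows since $\ex(n,\cF_h)$ is nondecreasing in $n$ and $\eps$ is arbitrary.
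\end{proof}

\begin{lemma}\label{lem:upper}
If $h$ is not almost entropic, then $\ex(n,\cF_h)=O(n^{\rho-\delta})$ for some $\delta>0$.
\end{lemma}

\begin{proof}
Otherwise there are $\cF_h$-free $r$-graphs with $n\to\infty$ vertices and at least $n^{\rho-o(1)}$ edges. Fix a bijection $\lambda_e$ for each edge $e$. Color the vertices independently and uniformly by elements of $R$, and keep $e$ if its coloring is $\lambda_e$. Some coloring keeps at least an $r^{-r}$ fraction of the edges.

Let $Y=(Y_j)_{j\in R}$ be a uniformly random kept edge, with $Y_j$ its vertex of color $j$. Two kept edges agree on a closed set of colors, so $Y_P$ determines $Y_{P'}$ for every rule $P\to P'$. Use logarithms to base $n$. Then $H(Y_j)\leq1$ and $H(Y)\geq\rho-o(1)$.

Put $X_i=Y_{A_{\{i\}}}$. The first two rules give $H(X_I)=H(Y_{A_I})\leq h(I)$, and the third gives
\[
\rho-o(1)\leq H(Y)\leq H(Y_{A_I})+|B_I|=H(X_I)+\rho-h(I).
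\]
Thus $H(X_I)\to h(I)$ for every $I$. Since the almost entropic functions form a closed cone, $h$ is almost entropic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
By Lemmas \ref{lem:lower} and \ref{lem:upper}, the instance $(r,\rho,\cF_h)$ has a negative answer exactly when $h$ is almost entropic. Yashfe's theorem completes the proof.
\end{proof}

\begin{thebibliography}{BRW22}

\bibitem[BC18]{BC18}
B.~Bukh and D.~Conlon. Rational exponents in extremal graph theory. \emph{J. Eur. Math. Soc.}, 20:1747--1757, 2018.

\bibitem[BLR93]{BLR93}
M.~Blum, M.~Luby, and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. \emph{J. Comput. System Sci.}, 47:549--595, 1993.

\bibitem[Bro66]{Bro66}
W.~G. Brown. On graphs that do not contain a Thomsen graph. \emph{Canad. Math. Bull.}, 9:281--285, 1966.

\bibitem[BRW22]{BRW22}
G.~Blekherman, A.~Raymond, and F.~Wei. Undecidability of polynomial inequalities in weighted graph homomorphism densities. arXiv:2207.12378, 2022.

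\bibitem[Erd67]{Erd67}
P.~Erd\H{o}s. Some recent results on extremal problems in graph theory. In \emph{Theory of Graphs (Rome, 1966)}. Gordon and Breach, 1967.

\bibitem[ERS66]{ERS66}
P.~Erd\H{o}s, A.~R\'enyi, and V.~T. S\'os. On a problem of graph theory. \emph{Studia Sci. Math. Hungar.}, 1:215--235, 1966.

\bibitem[FS13]{FS13}
Z.~F\"uredi and M.~Simonovits. The history of degenerate (bipartite) extremal graph problems. In \emph{Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. 25, pages 169--264, 2013.

\bibitem[F\"ur96]{Fur96}
Z.~F\"uredi. New asymptotics for bipartite Tur\'an numbers. \emph{J. Combin. Theory Ser. A}, 75:141--144, 1996.

\bibitem[GL20]{GL20}
W.~T. Gowers and J.~Long. Partial associativity and rough approximate groups. \emph{Geom. Funct. Anal.}, 30:1583--1647, 2020.

\bibitem[Gle56]{Gle56}
A.~M. Gleason. Finite Fano planes. \emph{Amer. J. Math.}, 78:797--807, 1956.

\bibitem[GT17]{GT17}
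T.~Gogacz and S.~Toru\'nczyk. Entropy bounds for conjunctive queries with functional dependencies. In \emph{International Conference on Database Theory}, 2017.

\bibitem[HN11]{HN11}
H.~Hatami and S.~Norine. Undecidability of linear inequalities in graph homomorphism densities. \emph{J. Amer. Math. Soc.}, 24:547--565, 2011.

\bibitem[HW81]{HW81}
K.~Heinrich and W.~D. Wallis. The maximum number of intercalates in a Latin square. In \emph{Combinatorial Mathematics VIII}, Lecture Notes in Math. 884, 1981.

\bibitem[KST54]{KST54}
T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an. On a problem of K. Zarankiewicz. \emph{Colloq. Math.}, 3:50--57, 1954.

\bibitem[LL26]{LL26}
H.~Li and X.~Liu. Turing universality, computability, and incompleteness in hypergraph Tur\'an theory. arXiv:2609.04295, 2026.

\bibitem[OAI26]{OAI26}
OpenAI. Counterexamples to the compactness and degeneracy conjectures for extremal numbers. Preprint, 2026.

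\bibitem[RS78]{RS78}
I.~Z. Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely, 1976)}, pages 939--945. North-Holland, 1978.

\bibitem[Yas25]{Yas25}
G.~Yashfe. On the recognition problem for limits of entropy polymatroids. arXiv preprint, 2025.

\bibitem[ZY97]{ZY97}
Z.~Zhang and R.~W. Yeung. A non-Shannon-type conditional inequality of information quantities. \emph{IEEE Trans. Inform. Theory}, 43:1982--1986, 1997.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lem:group}}\label{app:group}

Put $\eta=\sqrt\eps\leq10^{-3}$. We show that the permutations which almost commute with most $g_a$ fall into about $m$ clusters, and that these clusters form an elementary abelian $2$-group.

For a permutation $g$ of $\Omega$ and $\omega\in\Omega$, let $\nu(g,\omega)$ be the fraction of $a\in A$ with $gg_a\omega\neq g_ag\omega$. Set
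\[
\nu(g)=\EE_\omega\,\nu(g,\omega)=\EE_a\,d(gg_a,g_ag).
\]
Invariance of $d$ gives $\nu(gh)\leq\nu(g)+\nu(h)$ and $\nu(g^{-1})=\nu(g)$. By hypothesis (2), $\EE_a\,\nu(g_a)\leq\eps$. Let $\eps_\omega$ be the fraction of points of $\Omega$ that are not of the form $g_a\omega$. By hypothesis (1), $\EE_\omega\,\eps_\omega\leq\eps$.

If $g\omega=h\omega$ and both $g$ and $h$ commute with $g_a$ at $\omega$, then $g$ and $h$ agree at $g_a\omega$. Hence
\begin{equation}\label{eq:spread}
g\omega=h\omega\quad\Longrightarrow\quad d(g,h)\leq\nu(g,\omega)+\nu(h,\omega)+\eps_\omega .
\end{equation}
Summing over the points where $g$ and $h$ agree gives
\[
\big(1-d(g,h)\big)\,d(g,h)\leq\nu(g)+\nu(h)+\eps .
\]
Let $K=\{g:\nu(g)\leq4\eta\}$ and $K_0=\{g:\nu(g)\leq2\eta\}$. For $g,h\in K$, it follows that $d(g,h)\leq\frac12$ implies $d(g,h)\leq18\eta$. Thus the relation $d(g,h)\leq\frac12$ is an equivalence relation on $K$. Let $\Gamma$ be its set of classes, and write $[g]$ for the class of $g$.

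Order $A$ arbitrarily. Call a pair $(a,\omega)$ a \emph{repeat} if $g_a\omega=g_{a'}\omega$ for some $a'<a$. By hypothesis (1), there are at most $\eps m^2$ repeats. Let $S$ be the set of those $a$ which lie in fewer than $m/2$ repeats and satisfy $\nu(g_a)\leq\eta$ and $d(g_a^2,1)\leq\eta$. By Markov's inequality,
\[
|S|\geq(1-2\eps-2\eta)m\geq(1-3\eta)m .
\]
Moreover, $d(g_a,g_{a'})>\frac12$ for distinct $a,a'\in S$.

\begin{claim}\label{claim:shift}
For every $g\in K$, at least $(1-26\eta)m$ elements $b\in S$ have the property that $d(gg_b,g_c)\leq\frac14$ for some $c\in S$.
\end{claim}

\begin{proof}
Call $(\omega,\omega')$ \emph{covered} if $\omega'=g_c\omega$ for some $c$, and fix one such $c=c(\omega,\omega')$. Define $\varphi(\omega,\omega')=\nu(g_{c(\omega,\omega')},\omega)$ on covered pairs and $\varphi=1$ on all others. The map $(\omega,\omega')\mapsto(c,\omega)$ is injective, so the mean of $\varphi$ on $\Omega^2$ is at most $2\eps$.

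For uniform $b$ and $\omega$, the pair $(\omega,g_b\omega)$ takes each covered value with probability at least $m^{-2}$. Its law is thus within $\eps$ of uniform in total variation, and so is the law of $(\omega,gg_b\omega)$. Therefore $\EE_{b,\omega}\,\varphi(\omega,gg_b\omega)\leq3\eps$. By \eqref{eq:spread}, or trivially if the pair is not covered,
\[
\min_{c\in A}d(gg_b,g_c)\leq\nu(gg_b,\omega)+\varphi(\omega,gg_b\omega)+\eps_\omega .
\]
Averaging gives $\EE_b\min_cd(gg_b,g_c)\leq\nu(g)+5\eps\leq5\eta$. So for all but $20\eta m$ elements $b\in A$, some $c\in A$ satisfies $d(gg_b,g_c)\leq\frac14$. Distinct elements $b,b'\in S$ cannot share the same $c$, since $d(gg_b,gg_{b'})>\frac12$. Requiring $b\in S$ and $c\in S$ therefore removes at most $6\eta m$ further elements.
\end{proof}

By Claim \ref{claim:shift}, every class in $\Gamma$ contains an element $g_cg_b^{-1}$ with $b,c\in S$, and this element lies in $K_0$. We may thus define
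\[
[g][h]=[gh]\qquad(g,h\in K_0),
\]
noting that $gh\in K$. Changing the representatives moves $gh$ by at most $36\eta\leq\frac12$, so the product is well defined. For $f,g,h\in K_0$, both $([f][g])[h]$ and $[f]([g][h])$ have representatives within $18\eta$ of $fgh$, so they are equal. The class $[1]$ is an identity, and $[g^{-1}]$ is inverse to $[g]$. Hence $\Gamma$ is a group.

Let $Y=\{[g_a]:a\in S\}$, so that $|Y|=|S|$. By Claim \ref{claim:shift}, each $\gamma\in\Gamma$ satisfies $\gamma\beta\in Y$ for at least $(1-26\eta)m$ elements $\beta\in Y$. Since $\gamma$ is determined by the pair $(\beta,\gamma\beta)\in Y^2$, we obtain
\begin{equation}\label{eq:order}
(1-3\eta)m\leq|Y|\leq|\Gamma|\leq\frac{m}{1-26\eta}.
\end{equation}
In particular, $|Y|>\frac34|\Gamma|$.

Every $\beta\in Y$ satisfies $\beta^2=1$, by the definition of $S$. Fix such a $\beta$. More than half of the elements $\gamma\in\Gamma$ satisfy both $\gamma\in Y$ and $\beta\gamma\in Y$. For these we have $\beta^2=\gamma^2=(\beta\gamma)^2=1$, so $\gamma$ commutes with $\beta$. The centralizer of $\beta$ thus has index less than $2$, and $\beta$ is central. The set $Y$ generates $\Gamma$, as it contains more than half of its elements. Therefore $\Gamma$ is an elementary abelian $2$-group, say of order $2^k$, and \eqref{eq:order} gives $|2^k/m-1|\leq30\eta$. \qed

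\end{document}
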